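\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\eps{\varepsilon}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\s{\mathfrak s}
\newcommand\id{\mathrm{id}}
\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}
\begin{document}
\begin{center}
{\Large Uniform $W^{2,m}$ approximation for $G$-structures\\[2mm] and Tartar's conjecture for algebraic groups}\\[5mm]
Claude. Autonomous unpublished manuscript\\[6mm]
\begin{minipage}[c]{0.85\textwidth}\small
Let $G$ be a connected real algebraic matrix group. We consider Sobolev maps between manifolds with $G$-structures whose differential is $L^p$-close to a compact set of structure-preserving linear maps. Such maps can be approximated in $W^{1,p}$, at a linear rate, by maps with a universal $W^{2,m}$ bound if and only if $G$ is of finite type. The case $G=SO(n)$ is a recent theorem of Conti, Dolzmann and M\"uller. The main ingredient is a proof of Tartar's conjecture for connected algebraic groups: if $G$ has no rank-one connections, then approximate solutions of $Df\in K$, with $K\subset G$ compact, are strongly compact. We deduce a Friesecke--James--M\"uller estimate for all these groups of finite type, among them the Lorentz group.
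\end{minipage}
\end{center}

Keywords: geometric rigidity, $G$-structures, differential inclusions, gradient Young measures

MSC codes: 49J45, 53C10, 53C24, 35R70

\tableofcontents

\section{Introduction}

Friesecke, James and M\"uller \cite{FJM} proved that a gradient which is close to the group of rotations is equally close to one rotation. On a bounded connected Lipschitz set $U\subset\R^n$, $n\ge2$, and for $1<p<\infty$, the estimate reads
\begin{equation}\label{eq:FJM}
\min_{R\in SO(n)}\|Df-R\|_{L^p(U)}\le C\|\dist(Df,SO(n))\|_{L^p(U)}.
\end{equation}
It quantifies theorems of Liouville and Reshetnyak \cite{Res}. For Riemannian manifolds, compactness of almost isometric maps was shown in \cite{KMS}, and the linear estimate for self-maps of a closed manifold in \cite{CDM1}. On subdomains the linear estimate can fail. Conti, Dolzmann and M\"uller \cite{CDM2} therefore introduced \emph{uniform approximability}: an almost isometric map is, up to an error linear in its distortion, a map with a universal $W^{2,m}$ bound. They proved this for Riemannian manifolds and put it forward as the appropriate form of rigidity in geometry.

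This raises the question of which geometries have the property. The proofs of \eqref{eq:FJM} and of the result in \cite{CDM2} use that a rotation equals its cofactor matrix, so that almost isometric maps are almost harmonic. For Lorentzian metrics the corresponding identity produces a wave equation, and for most other structures no such identity is available. Here we answer the question for all structures with a connected algebraic structure group.

We call $G\subset GL(n,\R)$ \emph{connected algebraic} if it is the identity component of a real algebraic group, and we write $\g$ for its Lie algebra. A linear space of real matrices is \emph{elliptic} if it contains no matrix of rank one. It is \emph{of finite type} if the same holds for its complexification. For $\g$, the latter is equivalent to Cartan's condition that some prolongation vanishes \cite{GQS,Kob}.

A $G$-structure on an $n$-manifold is a smooth principal $G$-subbundle of the frame bundle. If $M$ and $N$ carry $G$-structures, let $\mathcal G$ be the bundle over $M\times N$ of linear maps $T_xM\to T_yN$ that send $G$-frames to $G$-frames. Norms refer to arbitrary fixed Riemannian metrics.

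\begin{theorem}[Uniform approximation]\label{th:main}
Let $G$ be connected algebraic, with $\g$ of finite type. Let $M$, $N$ be $n$-manifolds without boundary carrying $G$-structures, with $N$ compact, and let $\imath:N\to\R^d$ be an embedding. Let $U\subset\subset M$ be an open Lipschitz set, let $\mathcal K\subset\mathcal G$ be compact with nonempty fibres over $\overline U\times N$, and let $p,m\in(1,\infty)$. Then there is $C$ such that every $f\in W^{1,p}(U;N)$ admits $\hat f\in (C^1\cap W^{2,m})(U;N)$ with
\begin{align}
\|\imath\circ\hat f-\imath\circ f\|_{W^{1,p}(U)}&\le C\|\dist(df,\mathcal K)\|_{L^p(U)},\label{eq:main1}\\
\|d(\imath\circ\hat f)\|_{L^\infty(U)}+\|\nabla d(\imath\circ\hat f)\|_{L^m(U)}&\le C.\label{eq:main2}
\end{align}
If $\g$ is not of finite type, this fails for every $p=m$, already for maps from a cube to a flat torus.
\end{theorem}

The distance is taken in the fibre over $(x,f(x))$. For $G=SO(n)$ and $\mathcal K=\mathcal G$ one recovers \cite[Theorem~1.1]{CDM2}. The theorem also covers pseudo-Riemannian metrics of any signature, their conformal classes for $n\ge3$, and Grassmannian and quaternionic structures. In fact it covers every absolutely irreducible $G$ that contains neither the special linear nor the symplectic group. Reducible and non-reductive groups are allowed as well. No integrability of the structures is assumed.

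The main difficulty is qualitative. Tartar \cite{Ta} conjectured that approximate solutions of $Df\in K$ are strongly compact whenever no two elements of $K$ differ by a matrix of rank one. \v Sver\'ak \cite{Sv} proved this for connected sets of $2\times2$ matrices. In general it is false, both for sets of four points (see \cite{Mu1}) and for smooth connected manifolds with elliptic tangent spaces \cite{MS}. We show that it is true for connected algebraic groups, in every dimension.

\begin{theorem}[Tartar's conjecture for algebraic groups]\label{th:tartar}
For a connected algebraic group $G$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\g$ is elliptic.
\item[(ii)] No two elements of $G$ differ by a matrix of rank one.
\item[(iii)] Let $K\subset G$ be compact, $U\subset\R^n$ bounded and open, and $1\le p<\infty$. If $f_j\in W^{1,p}(U;\R^n)$, $f_j\to f$ in $L^1_\loc$ and $\dist(Df_j,K)\to0$ in $L^p(U)$, then $Df_j\to Df$ in $L^p(U)$.
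\end{enumerate}
\end{theorem}

Neither assumption on $G$ can simply be dropped. The Lie algebra of $O(n)$ is of finite type, but $O(n)$ has rank-one connections. The same is true of the closed connected group
\[
\Big\{\begin{pmatrix}\cos t&-\sin t\\ \sin t&\cos t\end{pmatrix}\oplus\begin{pmatrix}1&t\\0&1\end{pmatrix}:t\in\R\Big\},
\]
as one sees by taking $t=0$ and $t=2\pi$.

In flat space the approximation can be chosen to be an exact solution.

\begin{corollary}\label{cor:flat}
Let $G$ be connected algebraic with $\g$ of finite type, $K\subset G$ compact, $U\subset\R^n$ bounded, connected and Lipschitz, and $1<p<\infty$. There is $C$ such that every $f\in W^{1,p}(U;\R^n)$ admits a smooth $\phi$ with $D\phi\in G$ and
\begin{equation}\label{eq:flat}
\|Df-D\phi\|_{L^p(U)}\le C\|\dist(Df,K)\|_{L^p(U)}.
\end{equation}
\end{corollary}

For $G=SO_0(r,s)$ the map $\phi$ is affine, so \eqref{eq:FJM} holds for compact sets of Lorentz transformations. For the Euclidean conformal group, estimates of this kind are due to Faraco and Zhong \cite{FZ}. In all our results the constants depend on the compact set.

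We outline the proof. For Theorem~\ref{th:tartar} we show that every gradient Young measure on $G$ is a Dirac mass. First we treat groups that are defined by linear equations on minors. There, conjugating translations by a solution $f$ shows that the vector fields $(Df)^{-1}w$ solve a linear elliptic system, and a stopping-time argument turns the resulting Liouville theorem into compactness. This covers unipotent groups and all irreducible groups outside a short list. The groups on that list are handled by convexity, mostly through an invariant cone in an exterior power. A degeneration to the Levi factor and a lower semicontinuity theorem for diagonal matrices complete the argument. Next, a random walk on $G$ converts compactness into a Caccioppoli inequality, which gives a Liouville theorem for every $G$ of finite type. Finally, the approximation $\hat f$ is obtained from a fixed-point problem.

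Several ideas come from earlier work. Linearizing Liouville's theorem by means of conjugated translations is known in the conformal case, see \cite{Liu}. Invariant cones generated by a vector fixed by a maximal compact subgroup appear in \cite{Vi}. The control of quadratic errors by small mean oscillation goes back to John \cite{Jo}, see also \cite{KT}. For the passage from qualitative to linear rigidity compare \cite{FZ}, and see \cite{Bo} for a recent characterization of the submanifolds of matrix space with optimal rigidity estimates. The reduction to a local statement and the use of Smith's kernels at the boundary follow \cite{CDM2}.

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:main} derives Theorem~\ref{th:main} from Theorem~\ref{th:tartar}, which is proved in Section~\ref{sec:comp}, and from the Liouville theorem of Section~\ref{sec:liou}. Corollary~\ref{cor:flat} is proved in Section~\ref{sec:flat}.

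\section{Preliminaries}\label{sec:prelim}

We write $GL^+$ for the matrices with positive determinant and $\mathcal M$ for the Hardy--Littlewood maximal operator. The action of $X$ on the exterior algebra is $\Lambda X=\bigoplus_{k=0}^n\Lambda^kX$. A \emph{null Lagrangian} is a linear function of $\Lambda X$. For a space of matrices $\h$, let $\Pi_\h$ be the orthogonal projection onto $\h^\perp$, and set $\Pi=\Pi_\g$. If $\h$ is the Lie algebra of a closed group $H$, then for bounded $Y$
\begin{equation}\label{eq:tangent}
\big|\dist(I+Y,H)-|\Pi_\h Y|\big|\le C|Y|^2.
\end{equation}
If $\h$ is elliptic, Plancherel's theorem gives, for periodic $u$,
\begin{equation}\label{eq:planch}
\|Du\|_{L^2}\le C\|\Pi_\h Du\|_{L^2}.
\end{equation}

A \emph{gradient measure} is a compactly supported probability measure $\nu$ on matrices that satisfies Jensen's inequality for all quasiconvex functions. We denote its barycenter by $\bar\nu$. By \cite{KP}, these are exactly the limits of the distributions of $\bar\nu+Du_j$, where the $u_j$ are uniformly Lipschitz and vanish on the boundary of the unit cube. The Young measure of a bounded sequence of gradients is a gradient measure at almost every point. We use four facts.
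\begin{enumerate}
\item[(G1)] $\Lambda\bar\nu=\int\Lambda X\,d\nu$.
\item[(G2)] Gradient measures are preserved by maps $X\mapsto PXQ$ with $P$ linear and $Q$ linear and injective, and by weak limits with uniformly bounded supports. The first claim holds because $F(PXQ)$ is quasiconvex if $F$ is.
\item[(G3)] A gradient measure supported in an elliptic linear space is a Dirac mass, by \eqref{eq:planch}.
\item[(G4)] A gradient measure supported on diagonal matrices satisfies Jensen's inequality for all nonnegative separately convex functions of the diagonal entries with polynomial growth. This is due to M\"uller \cite{Mu2} for $2\times2$ matrices and to Lee, M\"uller and M\"uller \cite{LMM} in general.
\end{enumerate}

The next lemma is essentially due to Smith \cite{Sm}.

\begin{lemma}\label{lem:smith}
Let $\h$ be of finite type. On a connected open set, every distribution $v$ with $Dv\in\h$ is a polynomial of degree bounded in terms of $\h$. On a bounded Lipschitz set $\omega$ there are linear operators $T_0$, $T_1$ such that
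\begin{equation}\label{eq:smith}
u=T_1\Pi_\h Du+T_0u\qquad\text{for all }u\in W^{1,q}(\omega;\R^n),\ 1<q<\infty.
\end{equation}
They are bounded from $L^q$ to $W^{1,q}$ and from $W^{1,q}$ to $W^{2,q}$, with norms depending on $\omega$ only through its diameter and Lipschitz character.
\end{lemma}

\begin{proof}
The symbol $a\mapsto\Pi_\h(a\otimes\xi)$ is injective for every $\xi\in\C^n\setminus\{0\}$. The Nullstellensatz, applied to its maximal minors, gives $l$ and a homogeneous operator $\mathcal B$ of order $l-1$ with $D^lu=\mathcal B\,\Pi_\h Du$. This proves the first claim.

Given an open cone, Taylor's formula along rays, averaged over directions, gives $u=k_l*D^lu$ for compactly supported $u$. Here $k_l$ is smooth away from $0$, homogeneous of degree $l-n$, and supported in the cone. Moving $\mathcal B$ onto $k_l$, we get $u=k*\Pi_\h Du$ with $k$ of the same kind and of degree $1-n$.

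Choose a partition of unity $\theta_i$ on $\overline\omega$, cutoffs $\tilde\theta_i$ equal to $1$ on $\supp\theta_i$, and cones with kernels $k_i$, with the following property. If $x\in\omega\cap\supp\tilde\theta_i$, $y\in\supp k_i$ and $x-y\in\supp\theta_i$, then $x-y\in\omega$. With Stein's extension operator $\mathcal E$, set
\[
T_1F=\sum_i\tilde\theta_i\,k_i*(\theta_i\mathcal EF),\qquad
T_0u=\sum_i\tilde\theta_i\,k_i*\Pi_\h(\mathcal Eu\otimes D\theta_i).
\]
The formula for $\theta_i\mathcal Eu$ involves only values in $\omega$, and summing gives \eqref{eq:smith}. The bounds are the Calder\'on--Zygmund estimates \cite{St}.
\end{proof}

Finally, let $U\subset\R^n$ be open and connected, let $K\subset GL^+$ be compact, and let $f$ be locally Lipschitz with $Df\in K$ almost everywhere. Then $f$ is quasiregular. By the theorems of Reshetnyak and Chernavskii--V\"ais\"al\"a, the open set $U_f$ of points near which $f$ is injective is connected and has full measure, and the local inverses are quasiconformal \cite[Chapters I--II]{Ri}. Their differentials lie in $K^{-1}$, so they are locally Lipschitz. For $w\in\R^n$ and small $t$, define near a point of $U_f$
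\begin{equation}\label{eq:flow}
\phi_t=f^{-1}(f+tw),\qquad u_t=\phi_t-\id,\qquad v=(Df)^{-1}w.
\end{equation}
With $g=f^{-1}$ we have $u_t\circ g=g(\cdot+tw)-g$ and $D\phi_t\circ g=Dg(\cdot+tw)(Dg)^{-1}$. Hence $D\phi_t\in K^{-1}K$ and, locally,
\begin{equation}\label{eq:flowconv}
|u_t|\le C|t|,\qquad u_t/t\to v\ \text{ in }L^1,\qquad Du_t\to0\ \text{ in }L^1\qquad\text{as }t\to0.
\end{equation}

\section{Proof of the main theorem}\label{sec:main}

In this section $G$ is connected algebraic and, except in Step 4 below, $\g$ is of finite type. For $L\ge1$, an \emph{$L$-domain} is either $\R^n$ or a set $\{x_n<\gamma(x')\}$ with $\gamma$ an $L$-Lipschitz function. We first state the local result and deduce the theorem from it.

\begin{proposition}\label{prop:local}
Let $K\subset G$ be compact, $L\ge1$, $1<p\le m<\infty$ and $m>n$. There are $R,\delta,C>0$ with the following property. Let $\Omega$ be $\R^n$ or an $L$-domain with $\gamma(0)=0$, and set
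\[
\omega=\Omega\cap\big((-1,1)^{n-1}\times(-2nL,2nL)\big),\qquad \Omega_R=\Omega\cap B_R\supset\omega.
\]
Let $f:\Omega_R\to\R^n$ satisfy $|Df|\le L$, and let $P_1$, $P_2$ be matrix fields with $\|P_i-I\|_{W^{1,\infty}(\Omega_R)}\le\delta$. Then there is $\hat f\in W^{2,m}(\omega;\R^n)$ with
\[
\|\hat f-f\|_{W^{1,p}(\omega)}\le C\|\dist(P_1\,Df\,P_2,K)\|_{L^p(\Omega_R)},\qquad \|D\hat f\|_{W^{1,m}(\omega)}\le C.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume $m>n$ and $m\ge p$. Let $\eps=\|\dist(df,\mathcal K)\|_{L^p(U)}$. If $\eps$ exceeds a fixed threshold, a constant $\hat f$ will do, so we assume that $\eps$ is small. Let $\pi$ be the nearest-point projection onto $\imath(N)$.

\emph{Step 1: Truncation.}
We have $|df|\le\dist(df,\mathcal K)+C$. Lipschitz truncation \cite[Proposition~A.1]{FJM} therefore gives a map with universal Lipschitz constant that is $C\eps$-close to $\imath\circ f$ in $W^{1,p}$ and differs from it on a set of measure at most $C\eps^p$. Its values are within $C\eps^{p/n}$ of $\imath(N)$, so we can compose it with $\pi$. This changes $\eps$ by at most a constant factor. We may thus assume that $f$ has a universal Lipschitz bound.

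\emph{Step 2: Local approximation.}
Fix $x_0\in\overline U$ and a chart centered at $x_0$ in which $U$ locally coincides with a domain $\Omega$ as in Proposition~\ref{prop:local}. Fix also a finite atlas of $N$. A ball around $x_0$, of radius independent of $f$, is mapped by $f$ well inside one of its charts. Let $\sigma_M$, $\sigma_N$ be local $G$-frames, viewed as matrix fields. For a fixed compact $K\subset G$ we have
\[
\dist\big(\sigma_N(f)^{-1}\,Df\,\sigma_M,K\big)\le C\dist(df,\mathcal K).
\]
Conjugate $G$ and $K$ by $\sigma_M(x_0)$, and compose $f$ with a linear map that is bounded together with its inverse. The matrix on the left then becomes $P_1\,Df\,P_2$, where the $P_i$ are uniformly Lipschitz and $P_i(0)=I$. For a small $r$ independent of $f$, Proposition~\ref{prop:local} applies to $f(r\,\cdot)/r$. It gives an approximation in a neighbourhood of $x_0$ that does not depend on $f$.

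\emph{Step 3: Gluing.}
Cover $\overline U$ by finitely many of these neighbourhoods, with a partition of unity $\theta_i$ and approximations $\hat f_i$. The maps $f$ and $\hat f_i$ are uniformly Lipschitz and close in $L^p$, hence uniformly close. So $\hat f_i$ takes values in the chart, and
\[
\hat f=\imath^{-1}\circ\pi\Big(\sum_i\theta_i\,\imath\circ\hat f_i\Big)
\]
is well defined. The product and chain rules give \eqref{eq:main1} and \eqref{eq:main2}.

\emph{Step 4: Necessity of finite type.}
Suppose that $0\ne a\otimes\xi\in\g_\C$. Multiplying $\xi$ by a complex number, we may assume $\xi=\xi'+i\xi''$ with $\xi'\perp\xi''$ and $\xi''\ne0$. Let $U$ be a unit cube with edges parallel to $\xi''$ and, if it is nonzero, to $\xi'$. Let $u_k=c_k\operatorname{Re}(a\,e^{k\xi\cdot x})$, normalized by $\|Du_k\|_{L^\infty(U)}=1$. Then $Du_k\in\g$ and $\lambda_k:=\|Du_k\|_{L^p(U)}\ge ck^{-1/p}$. Moreover, $Du_k$ changes sign under translation by $h_k=\pi\xi''/(k|\xi''|^2)$.

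Let $K$ be a compact neighbourhood of $I$ in $G$, and view $f=\id+\delta u_k$ as a map to $\R^n/\mathbb Z^n$. For small $\delta$, \eqref{eq:tangent} gives $\dist(Df,K)\le C\delta^2|Du_k|$. If \eqref{eq:main1} and \eqref{eq:main2} held with $m=p$, comparing $Df$ with its translate by $h_k$ would give
\[
c\,\delta\lambda_k\le C\delta^2\lambda_k+C/k.
\]
This is false for small $\delta$ and large $k$.
\end{proof}

Theorem~\ref{th:tartar} and the Liouville theorem enter the proof of Proposition~\ref{prop:local} only through the following lemma.

\begin{lemma}\label{lem:qual}
Given $K$, $L$ and $\eta>0$, there are $R_0\ge1$ and $\delta_0>0$ such that the following holds. Let $\Omega$ be an $L$-domain, $x\in\Omega$, $s>0$, and $|Df|\le L$ in $\Omega\cap B_{R_0s}(x)$. If
\[
\int_{\Omega\cap B_{R_0s}(x)}\dist(Df,K)\le\delta_0s^n,
\]
then $\int_{\Omega\cap B_s(x)}|Df-A|\le\eta s^n$ for some $A\in K$.
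\end{lemma}

\begin{proof}
We may take $x=0$ and $s=1$. If the claim fails, we find counterexamples $\Omega_j$, $f_j$ with $R_0=j$, $\delta_0=1/j$ and $f_j(0)=0$. Along a subsequence the $\Omega_j$ converge locally to an $L$-domain $\Omega$, and $f_j\to f$ locally uniformly in $\Omega$. By Theorem~\ref{th:tartar}, $Df_j\to Df$ in $L^1_\loc(\Omega)$, so $Df\in K$. By Proposition~\ref{prop:liouville}, $(Df)^{-1}$ is a polynomial. It is bounded on $\Omega$, which contains a cone, so it is constant. Since $|Df_j|\le L$, we get $\int_{\Omega_j\cap B_1}|Df_j-Df|\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
We use parameters $0<\delta\le\eta\le\kappa\le1$, chosen in the order $\kappa$, $\eta$, $\delta$. The constants $C$ in this proof do not depend on them. Let $e=\dist(P_1DfP_2,K)$, extended by zero, and $\eps=\|e\|_{L^p}$. The sets $\omega$ have uniform Lipschitz character and are uniformly bi-Lipschitz images of a cube. Their diameter is less than some $s_0=s_0(n,L)$.

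\emph{Step 1: Small oscillation.}
Take $R_0$, $\delta_0$ from Lemma~\ref{lem:qual}, and set $R=(R_0+1)s_0$. Let $Z=\{x\in\omega:\mathcal Me(x)>\delta\}$, so that
\begin{equation}\label{eq:Z}
|Z|\le C\delta^{-p}\eps^p.
\end{equation}
We have $\dist(Df,K)\le e+C\delta$. If $\delta$ is small, the lemma therefore applies at all $x\in\omega\setminus Z$ and all $s\le s_0$. If $Z=\omega$, then $\eps\ge c\delta$ and a constant $\hat f$ will do. Otherwise there is $A\in K$ with $\|Df-A\|_{L^1(\omega)}\le C\eta$. Write $f=A(\id+u)+c$, where $u$ has mean zero on $\omega$. Then $|Du|\le C$ and $\|u\|_{W^{1,m}(\omega)}\le C\eta^{1/m}$.

\emph{Step 2: The fixed point.}
Fix a smooth compactly supported map $\mathbf n:\R^{n\times n}\to\g^\perp$ that vanishes on $G$ and satisfies $D\mathbf n(I)=\Pi$. Set
\[
H(x,Y)=\Pi Y-\mathbf n\big(A^{-1}P_1(x)A\,(I+Y)\,P_2(x)\big).
\]
For bounded $Y$,
\begin{equation}\label{eq:H}
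|H(x,0)|+|D_xH(x,Y)|\le C\delta,\qquad|D_YH(x,Y)|\le C(\delta+|Y|).
\end{equation}
Moreover, $\Pi Du=H(\cdot,Du)+F$ with $|F|\le Ce$. Lemma~\ref{lem:smith} gives
\begin{equation}\label{eq:u}
u=T_0u+T_1H(\cdot,Du)+T_1F.
\end{equation}
Consider the map $z\mapsto T_0u+T_1H(\cdot,Dz)$ on the set $\{\|z\|_{W^{2,m}(\omega)}\le\kappa\}$, which is complete in the $W^{1,p}$ metric. Its elements satisfy $|Dz|\le C\kappa$, because $m>n$. By \eqref{eq:H}, the image of $z$ has $W^{2,m}$ norm at most $C(\eta^{1/m}+\kappa^2)$, and the map is $C\kappa$-Lipschitz in $W^{1,p}$. For small $\kappa$, and $\eta$ small depending on $\kappa$, there is thus a fixed point $\hat u$.

\emph{Step 3: The error.}
Let $y=u-\hat u$. From \eqref{eq:H} and \eqref{eq:u},
\begin{equation}\label{eq:err}
\|y\|_{W^{1,p}}\le C\eps+C\kappa\|Dy\|_{L^p}+C\|Dy\|_{L^{2p}}^2.
\end{equation}
Let $(Dy)^\#(x)$ be the supremum over $s\le s_0$ of the mean oscillation of $Dy$ on $\omega\cap B_s(x)$. By Step 1 it is at most $C\kappa$ outside $Z$. Everywhere, it is bounded by $C$ and by $C\mathcal M(|Dy|\chi_\omega)$. Also $\|Dy\|_{L^1}\le C\kappa$. The Fefferman--Stein inequality \cite{FS}, in its local form, and the maximal theorem give
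\[
\|Dy\|_{L^{2p}}^{2p}\le C\int_\omega\big((Dy)^\#\big)^{2p}+C\|Dy\|_{L^1}^{2p}\le C\kappa^p\|Dy\|_{L^p}^p+C|Z|.
\]
Insert this and \eqref{eq:Z} in \eqref{eq:err}. For small $\kappa$ we obtain $\|y\|_{W^{1,p}}\le C\eps/\delta$. The map $\hat f=A(\id+\hat u)+c$ has the required properties.
\end{proof}

\section{Compactness}\label{sec:comp}

Call a set of matrices \emph{stiff} if every gradient measure supported in it is a Dirac mass. We prove the following.

\begin{proposition}\label{prop:stiff}
A connected algebraic group with elliptic Lie algebra is stiff.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:tartar} from Proposition~\ref{prop:stiff}]
Assume (i), and let $f_j$ be as in (iii). By Zhang's truncation lemma \cite{Zh}, on each ball $f_j$ can be replaced by a uniformly Lipschitz sequence with the same Young measure. This Young measure is supported in $K$, so it consists of Dirac masses. Hence $Df_j\to Df$ in measure. Since $|Df_j|^p$ is equi-integrable, (iii) follows. Fine laminates show that (iii) implies (ii). If $Y\in\g$ has rank one, then so does $e^Y-I$, so (ii) implies (i).
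\end{proof}

\subsection{Groups defined by minors}

For a subgroup $G\subset GL^+$, let $\mathcal A$ be the linear span of $\{\Lambda X:X\in G\}$. It is an associative algebra with unit, so
\[
\hat G=\{X\in GL^+:\Lambda X\in\mathcal A\}
\]
is a closed group containing $G$. It is the common zero set in $GL^+$ of the null Lagrangians $\mathcal N$ that vanish on $G$. Its Lie algebra $\hat\g$ consists of those $Y$ whose action as a derivation of the exterior algebra lies in $\mathcal A$. Equivalently, $Y\in\hat\g$ if and only if $D\mathcal N(I)Y=0$ for all these $\mathcal N$.

\begin{lemma}\label{lem:hull}
Assume that $\hat\g$ is of finite type, or that $\hat\g$ is elliptic and $\hat G$ consists of upper triangular matrices with unit diagonal. Then $\hat G$ is stiff.
\end{lemma}

\begin{proof}
\emph{Step 1: If $f:\R^n\to\R^n$ is Lipschitz and $Df$ lies in a compact subset of $\hat G$, then $f$ is affine.}
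We use the notation \eqref{eq:flow}. If the null Lagrangian $\mathcal N$ vanishes on $G$, then $\mathcal N(I+Du_t)=0$. This expression is $D\mathcal N(I)Du_t$ plus a linear combination of minors of $Du_t$ of order at least two. Minors are divergences. By \eqref{eq:flowconv}, the integral of such a minor against a test function $\zeta$ is therefore bounded by
\[
C\int|D\zeta|\,|u_t|\,|Du_t|=o(t).
\]
Dividing by $t$, we find $Dv\in\hat\g$ in the sense of distributions on $U_f$.

In the first case, $v$ is a polynomial on the connected set $U_f$, which has full measure. In the second case, $f_i-x_i$ depends only on $x_{i+1},\dots,x_n$, so $f$ is injective and $U_f=\R^n$. By ellipticity the Fourier transform of $v$ is supported at the origin, and again $v$ is a polynomial. Since $v$ is bounded, it is constant. This holds for every $w$, so $Df$ is constant.

\emph{Step 2: Approximate solutions are almost affine on most cubes.}
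Let $\nu$ be a gradient measure with support $K\subset\hat G$. The set
\[
\hat K=\{X:\Lambda X\in\operatorname{conv}\Lambda K\}
\]
is a compact subset of $\hat G$, since the determinant is a component of $\Lambda X$. It contains $\bar\nu$ by (G1). Multiplying by $\bar\nu^{-1}$, we may assume $\bar\nu=I$.

Let $f_j=\id+z_j$ generate $\nu$, with $z_j$ uniformly Lipschitz, periodic, and zero on the boundary of the unit cube $\mathsf Q$. Set $e_j=\dist(Df_j,K)$ and
\[
\Gamma_j=\{x\in\mathsf Q:\mathcal Me_j(x)\le\|e_j\|_{L^1(\mathsf Q)}^{1/2}\}.
\]
Then $|\mathsf Q\setminus\Gamma_j|\to0$. We claim that there are $\delta_j\to0$ such that, for every dyadic cube $q\subset\mathsf Q$ that meets $\Gamma_j$, some affine map $\ell_q$ satisfies
\begin{equation}\label{eq:affine}
D\ell_q\in\hat K,\qquad|f_j-\ell_q|\le\delta_j\operatorname{diam}q\quad\text{on }q.
\end{equation}
Otherwise, rescale a sequence of offending cubes to unit size. The rescaled errors tend to zero in $L^1_\loc(\R^n)$. Up to constants, a subsequence of the rescaled maps converges locally uniformly. By weak continuity of minors, the gradient of the limit lies in $\hat K$. The limit is affine by Step 1, a contradiction.

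By \eqref{eq:affine}, $D\ell_q$ is within $C\delta_j$ of the average of $Df_j$ on $q$. It is also within $C\delta_j$ of $D\ell_{q'}$, where $q'$ is the parent of $q$.

\emph{Step 3: Stopping.}
Fix a small $\eta>0$. Select the maximal dyadic cubes $q$ that meet $\Gamma_j$ and satisfy $|D\ell_q-I|>\eta$. For large $j$ the cube $\mathsf Q$ is not selected, and the selected cubes satisfy $|D\ell_q-I|\le2\eta$. By Lebesgue's theorem, $|Dz_j|\le2\eta$ almost everywhere in the part of $\Gamma_j$ not covered by them.

In each selected cube replace $f_j$ by $\ell_q$, interpolating back to $f_j$ in a boundary layer of relative width $\delta_j^{1/2}$. By \eqref{eq:affine}, the resulting maps $\id+\tilde z_j$ are uniformly Lipschitz, and $\tilde z_j$ vanishes on $\partial\mathsf Q$. Outside a set of measure $o(1)$ we have $|D\tilde z_j|\le2\eta$ and $\dist(I+D\tilde z_j,\hat G)\le e_j$. Now \eqref{eq:tangent} and \eqref{eq:planch} give
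\[
\|D\tilde z_j\|_{L^2(\mathsf Q)}\le C\eta\|D\tilde z_j\|_{L^2(\mathsf Q)}+o(1).
\]
For small $\eta$ this forces $D\tilde z_j\to0$ in $L^2$. But $|D\tilde z_j|>\eta$ on most of each selected cube, so the total measure of these cubes tends to zero. Hence $Dz_j\to0$ in $L^2$, and $\nu=\delta_I$.
\end{proof}

\begin{lemma}\label{lem:unip}
A connected unipotent group with elliptic Lie algebra is stiff.
\end{lemma}

\begin{proof}
In a suitable basis, the group $G=\exp\g$ consists of upper triangular matrices with unit diagonal. These conditions are affine, so they hold on $\hat G$ too. For any such matrix $X$,
\[
\operatorname{adj}\big(I+s(X-I)\big)=\big(I+s(X-I)\big)^{-1}=\sum_{k=0}^{n-1}(-s)^k(X-I)^k.
\]
The entries on the left are null Lagrangians in $X$. Thus, on these matrices, the entries of each $(X-I)^k$, and hence of $\log X$, agree with null Lagrangians. The equation $\Pi\log X=0$ therefore extends from $G$ to $\hat G$. So $\hat G=G$, and Lemma~\ref{lem:hull} applies.
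\end{proof}

\subsection{Irreducible groups}

We use two classification theorems, for a complex vector space $W$ of dimension $n\ge2$.
\begin{enumerate}
\item[(C1)] If an irreducible Lie algebra $\h\subset\mathfrak{gl}(W)$ contains an element of rank one, then $[\h,\h]$ is $\mathfrak{sl}(W)$ or a symplectic algebra $\mathfrak{sp}(W)$ (Cartan; see \cite{GQS}).
\item[(C2)] If a semisimple Lie algebra $\s\subset\mathfrak{gl}(W)$ contains a nilpotent element with a single Jordan block, then it is $\mathfrak{sl}(W)$, $\mathfrak{sp}(W)$, $\mathfrak{so}(W)$ with $n$ odd, $\g_2\subset\mathfrak{so}_7$, or $\mathfrak{sl}_2$ in its irreducible representation of dimension $n$ \cite[Theorem~11.6]{Katz}.
\end{enumerate}

\begin{lemma}\label{lem:irred}
Let $G$ be a connected Lie group acting irreducibly on $V=\R^n$, $n\ge2$. If $\s=[\g,\g]$ is neither $\mathfrak{sl}(V)$ nor a symplectic algebra $\mathfrak{sp}(V)$, then $G$ is stiff.
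\end{lemma}

\begin{proof}
If $V$ is not absolutely irreducible, $G$ commutes with a complex structure. Complex linear maps have even real rank, so (G3) applies. Otherwise $\s$ is semisimple and absolutely irreducible, and the center of $\g$ consists of scalars. We may enlarge $G$ to $\R_+S$, where $S$ is the connected group with Lie algebra $\s$. If $\hat\g$ is of finite type, Lemma~\ref{lem:hull} applies. So assume that it is not.

\emph{Step 1: $\s$ is simple, and either $S$ preserves a nondegenerate symmetric form, or $\s_\C\cong\mathfrak{sl}_2$ and $n\ge3$.}
By (C1), $\h=[\hat\g_\C,\hat\g_\C]$ is $\mathfrak{sl}(V_\C)$ or $\mathfrak{sp}(V_\C)$, and it contains $\s_\C$. By the definition of $\hat\g$, every $\s_\C$-submodule of $\Lambda^kV_\C$ is $\h$-invariant. Choose Borel subalgebras $\mathfrak b\subset\s_\C$ and $\mathfrak b'\subset\h$ with $\mathfrak b\subset\mathfrak b'$.

Let $W\subset V_\C$ be a $\mathfrak b$-invariant subspace of dimension $k$. The line $\Lambda^kW$ generates an irreducible $\s_\C$-module, in which it is the only $\mathfrak b$-invariant line. This module is $\h$-invariant, so it contains a $\mathfrak b'$-invariant line, which must be $\Lambda^kW$. Hence $W$ is $\mathfrak b'$-invariant. Now $\mathfrak b'$ contains a nilpotent element with a single Jordan block. Therefore $\mathfrak b$ has exactly one invariant subspace $W_k$ of each dimension $k$.

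The nilradical of $\mathfrak b$ acts nontrivially on $W_{k+1}/W_{k-1}$, since otherwise this plane would contain two invariant lines. Its commutators act trivially there, so some simple root vector acts nontrivially. There is only one such simple root, namely the difference of the two weights. The sum of the simple root vectors is therefore strictly triangular for the flag $(W_k)$, with no zero on the superdiagonal. So it has a single Jordan block, and (C2) applies. The first two cases of (C2) are excluded by hypothesis. Here, and for the orthogonal cases, we use that an invariant bilinear form on $V_\C$ is a multiple of a real one.

By \cite{Mo1} there is an inner product on $V$ for which $S$ is closed under transposition. Each element of $S$ is then of the form $e^Pk$, with $P$ symmetric and $k$ in the connected group $S_0=S\cap SO(V)$. Let $\nu$ be a gradient measure on $G$.

\emph{Step 2: The case $S=S_0$.}
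This is Reshetnyak's argument. One has $|X|^n\ge n^{n/2}\det X$ for all $X$, with equality on $G$. By (G1),
\[
\int|X|^n\,d\nu=n^{n/2}\det\bar\nu\le|\bar\nu|^n,
\]
and strict convexity shows that $\nu$ is a Dirac mass.

\emph{Step 3: The case $S\ne S_0$.}
The group $S_0$ has an invariant subspace $W$ of dimension $k$ with $0<k<n$. Indeed, if $S$ preserves a symmetric form, the matrix of this form commutes with $S_0$ and is not scalar, and we take an eigenspace. In the other case $S_0$ is a circle and $n\ge3$.

Let $w$ span $\Lambda^kW$. It is fixed by $S_0$, and $\Lambda^ke^P$ is positive definite. Hence $\langle\Lambda^kX\,w,w\rangle>0$ for all $X\in S$. It follows that any two elements of the closed convex cone $\mathcal C$ generated by the orbit of $w$ have nonnegative inner product. So $\mathcal C$ contains no line, and it is generated by its extreme rays. It is invariant under $G$.

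Let $A=\bar\nu$. The entries of $\det X\,\Lambda^k(X^{-1})$ are minors of $X$. Thus (G1) gives $\det A>0$ and
\[
\Lambda^kA=\int\Lambda^kX\,d\nu,\qquad\det A\;\Lambda^k(A^{-1})=\int\det X\;\Lambda^k(X^{-1})\,d\nu.
\]
Both $\Lambda^kA$ and its inverse therefore map $\mathcal C$ into itself. So if $c$ spans an extreme ray, then $\Lambda^kA\,c=\int\Lambda^kX\,c\,d\nu$ spans one too. Extremality forces $\Lambda^kX\,c$ to lie on that ray for every $X\in\supp\nu$.

Fix $X_0\in\supp\nu$. We have shown that $X_0^{-1}\supp\nu$ lies in the closed normal subgroup $G'\subset G$ that fixes every extreme ray. If $G'$ contained $S$, then $S$, having no nontrivial characters, would fix $\mathcal C$ pointwise and hence preserve $W$. This contradicts irreducibility. As $\s$ is simple, $G'\cap S$ is discrete, hence central, hence scalar. So $\nu$ is supported in the elliptic space $\R X_0$, and (G3) applies.
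\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Proposition~\ref{prop:stiff}]
Let $\nu$ be a gradient measure on $G$. By the Levi decomposition \cite{Mo2}, $G=G_r\ltimes G_u$, where $G_u$ is connected and unipotent, and $G_r$ is connected algebraic and acts completely reducibly. Both Lie algebras are elliptic.

\emph{Step 1: Reduction to $G_r$.}
Let $F_0=0$, and let $F_k/F_{k-1}$ be the space of $G_u$-fixed vectors in $V/F_{k-1}$. This filtration is $G$-invariant and exhausts $V$. Choose $G_r$-invariant complements of $F_{k-1}$ in $F_k$, and let $\Delta_t$ act by $t^k$ on the $k$-th one. As $t\to\infty$, $\Delta_tX\Delta_t^{-1}$ tends to the $G_r$-component of $X\in G$, locally uniformly. By (G2), the distribution of this component is a gradient measure. If $G_r$ is stiff, then a translate of $\nu$ is supported in $G_u$, and Lemma~\ref{lem:unip} applies.

So assume $G=G_r$, and write $V=\bigoplus V_i$ with irreducible summands. After a translation, $I\in\supp\nu$. By (G2), restricting matrices to a sum of some of the $V_i$ maps $\nu$ to a gradient measure.

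\emph{Step 2: If $\dim V_i\ge2$, then $X|_{V_i}=I$ on $\supp\nu$.}
Call $V_i$ \emph{flexible} if $\dim V_i\ge2$ and the image of $[\g,\g]$ in $\mathfrak{gl}(V_i)$ is $\mathfrak{sl}(V_i)$ or $\mathfrak{sp}(V_i)$. For the other summands of dimension at least two, the claim is Lemma~\ref{lem:irred}.

Let $V_i$ be flexible, and let $\mathfrak a$ be the simple ideal of $\g$ that acts nontrivially on it. The image of $\mathfrak a$ in $\mathfrak{gl}(V_i)$ contains an element of rank one. By ellipticity, $\mathfrak a$ acts nontrivially, hence faithfully, on another summand $V_j$.

Suppose that $V_j$ is not flexible. Then every $X\in\supp\nu$ is the identity on $V_j$. Conjugation by $X$ preserves $\mathfrak a$, so it fixes $\mathfrak a$ pointwise. Hence $X|_{V_i}$ is scalar, and (G3) gives the claim.

Suppose that $V_j$ is flexible. Then $V_j$ is isomorphic to $V_i$ or to its dual as an $\mathfrak a$-module. Let $k=\dim V_i$. On $V_i\oplus V_j$ the elements of $G$ all have the form $(\lambda Y,\mu Y)$, or all have the form $(\lambda Y,\mu Y^{-T})$, with $\lambda,\mu>0$ and $\det Y=1$. So they lie in $GL^+(k)\otimes GL^+(2)$, or in $\R_+SO_0(k,k)$. Both groups act irreducibly on $\R^{2k}$. Their derived algebras have dimensions $k^2+2$ and $k(2k-1)$, which are less than $\dim\mathfrak{sp}(\R^{2k})$. Lemma~\ref{lem:irred} gives the claim.

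\emph{Step 3: The one-dimensional summands.}
By Step 2, $\nu$ is supported in the subgroup $T\subset G$ that acts trivially on all summands of dimension at least two. Its elements are described by their positive eigenvalues $a_1,\dots,a_l$ on the remaining summands. The group $T$ is closed and semialgebraic, so it has finitely many components. Thus $\log T$ is a linear subspace of $\R^l$. By ellipticity it contains no coordinate axis. Hence there is $c\in\R^l$, with $|c_i|>1$ for all $i$, such that $\prod a_i^{c_i}=1$ on $T$.

Let $s_i=\operatorname{sign}c_i$ and $\bar a_i=\int a_i\,d\nu$. By (G4), for every $t\in(0,\infty)^l$,
\begin{equation}\label{eq:sep}
\int\prod_i\big(s_i(a_i-t_i)\big)_+\,d\nu\ge\prod_i\big(s_i(\bar a_i-t_i)\big)_+.
\end{equation}
For $a>0$ we have
\[
a^{c_i}=c_i(c_i-1)\int_0^\infty\big(s_i(a-t)\big)_+\,t^{c_i-2}\,dt,
\]
and the weight is positive. Integrating \eqref{eq:sep} in $t$ gives $1\ge\prod\bar a_i^{c_i}$. The same argument for $-c$ gives the reverse inequality. By continuity, equality holds in \eqref{eq:sep} for every $t$.

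Fix $i$ and take $t_i=\bar a_i$. Choose the other $t_j$ so that $s_j(a_j-t_j)>0$ on $\supp\nu$. The right side of \eqref{eq:sep} vanishes, so $s_i(a_i-\bar a_i)\le0$ almost surely. This function has mean zero, so $a_i=\bar a_i$ almost surely. Thus $\nu$ is a Dirac mass.
\end{proof}

\section{Regularity of exact solutions}\label{sec:liou}

Compactness of a differential inclusion does not in general imply regularity of its solutions. For groups it does, and we prove this next. Throughout, $G$ is connected algebraic and $\g$ is of finite type.

\begin{proposition}\label{prop:liouville}
Let $U\subset\R^n$ be open and connected, and let $f:U\to\R^n$ be locally Lipschitz with $Df$ almost everywhere in a compact subset of $G$. Then $(Df)^{-1}$ agrees almost everywhere with a polynomial.
\end{proposition}

We first make Theorem~\ref{th:tartar} quantitative at the identity.

\begin{lemma}\label{lem:walk}
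For every compact $K\subset G$ with $I\in K$ there is $C$ such that all compactly supported Lipschitz maps $u$ satisfy
\[
\int\min\{|Du|^2,1\}\le C\int\dist(I+Du,K).
\]
\end{lemma}

\begin{proof}
By scaling and approximation, we may assume that $u$ is piecewise affine and supported in the unit cube $\mathsf Q$. Let $\sigma$ and $\eps$ be the integrals on the left and on the right. We derive a contradiction from a sequence with $\eps/\sigma\to0$.

Let $Y_1,Y_2,\dots$ be independent, each distributed as $I+Du$ on $\mathsf Q$, so that $\E Y_i=I$. Set $X_i=Y_1\cdots Y_i$. For an integer $k$, let $\tau$ be the minimum of $k$ and the first $i$ with $|X_i-I|\ge\frac12$.

The matrix $X_\tau$ is distributed as the gradient of a Lipschitz map $F$ on $\mathsf Q$ with $F=\id$ on $\partial\mathsf Q$. To construct $F$, start with the identity and repeat the following $k$ times. Exhaust each region on which the gradient is a constant $X$ with $|X-I|<\frac12$ by disjoint cubes, and add a rescaled copy of $Xu$ on each cube.

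Let $\Delta=\sum_{i\le\tau}\dist(Y_i,K)$. Then $\E\Delta=\eps\,\E\tau$ and $|X_\tau|\le C(1+\Delta)$. The convex function $\varphi(X)=(1+|X-I|^2)^{1/2}$ satisfies
\[
\E\varphi(XY_1)\ge\varphi(X)+c\sigma\qquad\text{for }|X-I|<\tfrac12.
\]
Therefore $c\sigma\,\E\tau\le\E\varphi(X_\tau)\le C+C\eps\,\E\tau$. For small $\eps/\sigma$ this gives $\E\tau\le C/\sigma$, uniformly in $k$. Hence $\E\Delta\le C\eps/\sigma$, and for large $k$ we have $|X_\tau-I|\ge\frac12$ with probability at least $\frac12$.

Let $Y_i'$ be a nearest point of $K$ to $Y_i$. Set $X_i'=Y_1'\cdots Y_i'\in G$ and $Z_i=X_i(X_i')^{-1}$. Then
\[
Z_i=\big(X_{i-1}Y_i(Y_i')^{-1}X_{i-1}^{-1}\big)Z_{i-1}.
\]
For $i\le\tau$, the first factor is within $C\dist(Y_i,K)$ of $I$. If $\Delta$ is below a small constant, it follows that $|Z_\tau-I|\le C\Delta$. In that case $X_\tau$ lies in a fixed compact subset of $GL^+$, so it is within $C\Delta$ of a fixed compact set $K'\subset G$. For larger $\Delta$ the same conclusion follows from $|X_\tau|\le C(1+\Delta)$.

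We have found maps $F$ with identity boundary values such that
\[
\int_{\mathsf Q}\dist(DF,K')\le C\eps/\sigma\to0,\qquad\big|\{|DF-I|\ge\tfrac12\}\big|\ge\tfrac12.
\]
Extend $F-\id$ periodically and rescale it to sufficiently small periods. The resulting sequence converges to the identity and contradicts Theorem~\ref{th:tartar}(iii) with $p=1$.
\end{proof}

\begin{lemma}\label{lem:cacc}
Let $K\subset G$ be compact. If $\psi$ is Lipschitz on $B_{2r}$ and $D\psi\in K$, then
\[
\int_{B_r}|D\psi-I|^2\le\frac Cr\int_{B_{2r}}|\psi-\id|.
\]
\end{lemma}

\begin{proof}
Enlarge $K$ so that it contains a neighbourhood of $I$ in $G$. By \eqref{eq:tangent},
\[
\dist\big(I+\theta(X-I),K\big)\le C|X-I|^2\qquad\text{for }X\in K,\ \theta\in[0,1].
\]
For $r\le s<s'\le2r$, apply Lemma~\ref{lem:walk} to $\zeta(\psi-\id)$, where $\zeta$ is a cutoff between $B_s$ and $B_{s'}$. The integrand on the right vanishes outside the annulus. With $\Phi(s)=\int_{B_s}|D\psi-I|^2$ we get
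\[
\Phi(s)\le C\big(\Phi(s')-\Phi(s)\big)+\frac C{s'-s}\int_{B_{2r}}|\psi-\id|.
\]
Add $C\Phi(s)$ to both sides, divide by $1+C$, and iterate along radii that increase geometrically to $2r$. This gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liouville}]
We use the notation \eqref{eq:flow}, on a ball $B$ such that $f$ is bi-Lipschitz on $8B$. For small $t>0$ and small $h\in\R^n$, set $\psi(y)=\phi_t(\phi_t^{-1}(y)+h)-h$. Its gradient lies in a fixed compact subset of $G$. At $y=\phi_t(x)$ we have
\[
\psi(y)-y=u_t(x+h)-u_t(x),\qquad D\psi(y)=D\phi_t(x+h)\,D\phi_t(x)^{-1}.
\]
Apply Lemma~\ref{lem:cacc} on $2B\subset4B$ and change variables:
\[
\int_B|Du_t(\cdot+h)-Du_t|^2\le C\int_{5B}|u_t(\cdot+h)-u_t|.
\]
Now average in $h$ against a mollifier $\rho_\delta$. Since $|\rho_\delta*Du_t|\le Ct/\delta$, we obtain
\[
\int_B|Du_t|^2\le C\sup_{|h|\le\delta}\int_{5B}|u_t(\cdot+h)-u_t|+C\frac{t^2}{\delta^2}.
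\]
By \eqref{eq:flowconv}, it follows that
\[
\limsup_{t\to0}\frac1t\int_B|Du_t|^2\le C\sup_{|h|\le\delta}\int_{5B}|v(\cdot+h)-v|,
\]
and the right side tends to zero with $\delta$. Since $I+Du_t\in G$, \eqref{eq:tangent} gives $\|\Pi Du_t\|_{L^1(B)}=o(t)$. Hence $\Pi Dv=0$ on $U_f$. By Lemma~\ref{lem:smith}, $v=(Df)^{-1}w$ is a polynomial on this connected set of full measure, for every $w$.
\end{proof}

\section{Implications in flat space}\label{sec:flat}

For maps into $\R^n$, Steps 1--3 of the proof of Theorem~\ref{th:main} apply without the projection. For $m>n$, they give $\hat f$ with
\begin{equation}\label{eq:flatapprox}
\|Df-D\hat f\|_{L^p(U)}\le C\|\dist(Df,K)\|_{L^p(U)},\qquad\|D\hat f\|_{W^{1,m}(U)}\le C.
\end{equation}
We combine this with a linearization, as was done for $SO(n)$ in \cite[Section~7]{CDM2}. The difference is that the limiting solution need not be affine.

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
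Suppose that \eqref{eq:flat} fails with $C=j$ for maps $f_j$, and set $\eps_j=\|\dist(Df_j,K)\|_{L^p}$. Comparison with an affine $\phi$ shows that $\eps_j\to0$. Let $\hat f_j$ be given by \eqref{eq:flatapprox}. After adding constants and passing to a subsequence, $\hat f_j\to f_0$ in $C^1(\overline U)$, with $Df_0\in K$. By Proposition~\ref{prop:liouville}, $f_0$ is smooth with bounded derivatives.

Let $\mathcal P$ be the finite-dimensional space of polynomial vector fields $v$ with $Dv\in\g$. For small $v\in\mathcal P$, the time-one flow $\exp v$ is defined near $f_0(\overline U)$ and has its differential in $G$. By the inverse function theorem there are $v_j\to0$ in $\mathcal P$ such that, with $\phi_j=\exp(v_j)\circ f_0$, the map $\xi_j=\hat f_j-\phi_j$ is $L^2$-orthogonal to $\mathcal P\circ f_0$. We have $D\phi_j\in G$, and $\xi_j\to0$ in $C^1(\overline U)$. By \eqref{eq:tangent},
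\[
\big|\Pi\big((D\phi_j)^{-1}D\xi_j\big)\big|\le C\dist(D\hat f_j,K)+C|D\xi_j|^2,
\]
and therefore
\begin{equation}\label{eq:lin}
\big\|\Pi\big((Df_0)^{-1}D\xi_j\big)\big\|_{L^p}\le C\eps_j+o(1)\|D\xi_j\|_{L^p}.
\end{equation}

For any $\xi$, the field $\chi=(Df_0)^{-1}\xi$ satisfies
\[
D\chi=(Df_0)^{-1}D\xi-(Df_0)^{-1}\partial_\chi Df_0,
\]
and the last term lies in $\g$. So $\Pi D\chi=\Pi((Df_0)^{-1}D\xi)$. In particular, $v\mapsto(Df_0)^{-1}(v\circ f_0)$ maps $\mathcal P$ into itself. It is injective, hence bijective. The kernel of $\xi\mapsto\Pi((Df_0)^{-1}D\xi)$ is thus exactly $\mathcal P\circ f_0$.

Lemma~\ref{lem:smith} gives $\|\chi\|_{W^{1,p}}\le C\|\Pi D\chi\|_{L^p}+C\|\chi\|_{L^p}$. By Rellich's theorem, the last term can be dropped when $\xi$ is orthogonal to the kernel. With \eqref{eq:lin} this yields $\|\xi_j\|_{W^{1,p}}\le C\eps_j$ for large $j$. Hence $\|Df_j-D\phi_j\|_{L^p}\le C\eps_j$, a contradiction.
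\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}\small
\bibitem{Bo} M.~Borken, A characterization of submanifolds of $\R^{m\times n}$ satisfying optimal rigidity estimates, arXiv:2609.13218.
\bibitem{CDM1} S.~Conti, G.~Dolzmann, S.~M\"uller, Optimal rigidity estimates for maps of a compact Riemannian manifold to itself, arXiv:2402.06448.
\bibitem{CDM2} S.~Conti, G.~Dolzmann, S.~M\"uller, Uniform $W^{2,m}$ approximation of almost isometric maps, arXiv:2609.37249.
\bibitem{FZ} D.~Faraco, X.~Zhong, Geometric rigidity of conformal matrices, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 557--585.
\bibitem{FS} C.~Fefferman, E.~M.~Stein, $H^p$ spaces of several variables, Acta Math. 129 (1972), 137--193.
\bibitem{FJM} G.~Friesecke, R.~D.~James, S.~M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, Comm. Pure Appl. Math. 55 (2002), 1461--1506.
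\bibitem{GQS} V.~Guillemin, D.~Quillen, S.~Sternberg, The classification of the irreducible complex algebras of infinite type, J. Analyse Math. 18 (1967), 107--112.
\bibitem{Jo} F.~John, Uniqueness of non-linear elastic equilibrium for prescribed boundary displacements and sufficiently small strains, Comm. Pure Appl. Math. 25 (1972), 617--634.
\bibitem{Katz} N.~M.~Katz, \emph{Gauss Sums, Kloosterman Sums, and Monodromy Groups}, Ann. of Math. Studies 116, Princeton University Press, 1988.
\bibitem{KP} D.~Kinderlehrer, P.~Pedregal, Characterizations of Young measures generated by gradients, Arch. Rational Mech. Anal. 115 (1991), 329--365.
\bibitem{Kob} S.~Kobayashi, \emph{Transformation Groups in Differential Geometry}, Springer, 1972.
\bibitem{KT} J.~Kristensen, A.~Taheri, Partial regularity of strong local minimizers in the multi-dimensional calculus of variations, Arch. Ration. Mech. Anal. 170 (2003), 63--89.
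\bibitem{KMS} R.~Kupferman, C.~Maor, A.~Shachar, Reshetnyak rigidity for Riemannian manifolds, Arch. Ration. Mech. Anal. 231 (2019), 367--408.
\bibitem{LMM} J.~Lee, P.~F.~X.~M\"uller, S.~M\"uller, Compensated compactness, separately convex functions and interpolatory estimates between Riesz transforms and Haar projections, Comm. Partial Differential Equations 36 (2011), 547--601.
\bibitem{Liu} Z.~Liu, Another proof of the Liouville theorem, Ann. Acad. Sci. Fenn. Math. 38 (2013), 327--340.
\bibitem{Mo1} G.~D.~Mostow, Self-adjoint groups, Ann. of Math. 62 (1955), 44--55.
\bibitem{Mo2} G.~D.~Mostow, Fully reducible subgroups of algebraic groups, Amer. J. Math. 78 (1956), 200--221.
\bibitem{Mu1} S.~M\"uller, Variational models for microstructure and phase transitions, Lecture Notes in Math. 1713, Springer, 1999, 85--210.
\bibitem{Mu2} S.~M\"uller, Rank-one convexity implies quasiconvexity on diagonal matrices, Internat. Math. Res. Notices 1999, 1087--1095.
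\bibitem{MS} S.~M\"uller, V.~\v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, Ann. of Math. 157 (2003), 715--742.
\bibitem{Res} Yu.~G.~Reshetnyak, \emph{Stability Theorems in Geometry and Analysis}, Kluwer, 1994.
\bibitem{Ri} S.~Rickman, \emph{Quasiregular Mappings}, Springer, 1993.
\bibitem{Sm} K.~T.~Smith, Formulas to represent functions by their derivatives, Math. Ann. 188 (1970), 53--77.
\bibitem{St} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{Sv} V.~\v Sver\'ak, On Tartar's conjecture, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 405--412.
\bibitem{Ta} L.~Tartar, The compensated compactness method applied to systems of conservation laws, in: \emph{Systems of Nonlinear Partial Differential Equations}, Reidel, 1983, 263--285.
\bibitem{Vi} E.~B.~Vinberg, Invariant convex cones and orderings in Lie groups, Funct. Anal. Appl. 14 (1980), 1--10.
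\bibitem{Zh} K.~Zhang, A construction of quasiconvex functions with linear growth at infinity, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 19 (1992), 313--326.
\end{thebibliography}
\end{document}
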